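\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bM}{\underline{M}}
\newcommand{\bE}{\underline{E}}
\newcommand{\bD}{\underline{D}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\CT}{\operatorname{CT}}

\begin{document}

\title{Hitting Sets for Unrestricted Circuits and Formulas}
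\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known lower bounds for general arithmetic circuits and formulas are too
weak to be fed into the usual conversions of hardness into pseudorandomness.
We construct hitting sets that match these lower bounds, without any hypothesis
and in every characteristic. For circuits in $n$ variables with $s$
multiplications their size is $n2^{O(s)}$, whatever the degree. The associated
generator has polynomial degree and seed length $O(1+s/\log n)$, which answers a
question of Andrews (FOCS 2022). For formulas with $s\ge n$ leaves the size is
$s^{O(\sqrt s)}$. This is subexponential for all formulas of size $n^{2-\delta}$,
in particular for those reading each variable a bounded number of times.
The result for circuits rests on a bound of $2^{O(n+s)}$ for the number of
vertices of the Newton polytope. We prove it by a perturbation argument in which
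a computation in characteristic~$p$ is treated as an approximative computation
in characteristic zero. The hitting sets also work for approximative circuits
and formulas.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{se:intro}

To find out whether a circuit computes the zero polynomial, one evaluates it at
a random point. How to do this deterministically is a central problem of
algebraic complexity. Heintz and Schnorr~\cite{HS80} showed that few test points
suffice, but their proof does not exhibit the points. Conversely, an explicit
set of test points yields a hard polynomial. One can therefore hardly expect
to test identities for circuits against which one has no lower bounds.

For unrestricted circuits and formulas we do have lower bounds, if modest ones.
Baur and Strassen~\cite{BS83} proved that $X_1^n+\dots+X_n^n$ requires
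$\Omega(n\log n)$ multiplications. Nearly quadratic and quadratic bounds on
formula size are due to Kalorkoti~\cite{Kal85} and to Chatterjee, Kumar, She and
Volk~\cite{CKSV22}. Our purpose is to show that identity testing can be carried
as far as these bounds.

Throughout, $k$ is an infinite field of arbitrary characteristic. Our
constructions need from $k$ only a supply of distinct elements and one element
of large multiplicative order. Over a finite field, the test points are taken in
a sufficiently large extension.

\subsection{Hardness, Randomness, and Factors}

A {\em hitting set} for a class of polynomials in $k[X_1,\dots,X_n]$ is a subset
of $k^n$ on which no nonzero member of the class vanishes identically. We call it
{\em explicit} if it can be listed with a number of operations polynomial in
$n$ and in the stated bound on its size. A {\em generator} of {\em seed
length}~$\ell$ is a polynomial map $G\colon k^\ell\to k^n$ with $f\circ G\ne0$ for
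all nonzero members~$f$. For polynomials of degree $d$, it provides a hitting
set of size $(d\deg G+1)^\ell$. Thus a generator of polynomial degree is of
interest once $\ell$ is a small fraction of~$n$.

Kabanets and Impagliazzo~\cite{KI04} derive generators from superpolynomial lower
bounds. If their generator fails, the graph of the hard polynomial is a factor
of an easy polynomial, and one appeals to a theorem on the complexity of factors.
This step and the substitutions preceding it cost a polynomial factor, which
consumes the lower bounds quoted above. Two questions remain.
\begin{enumerate}
\item[(A)] Is there an explicit generator of polynomial degree and nontrivial
seed length for circuits with $O(n\log n)$ multiplications?
\item[(B)] Is there an explicit hitting set of subexponential size for formulas
of size $n^{2-\delta}$, or at least for formulas of linear size?
\end{enumerate}

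Question (A) is raised by Andrews~\cite[\S1.1]{And22}, whose work is closest to
ours. In characteristic zero, he turns lower bounds on the border rank of matrix
multiplication into a generator for circuits with $s$ multiplications.
Unconditionally its seed length is $O(\sqrt{ns})$, which is nontrivial when $s$
is a small fraction of~$n$. He observes that going beyond $O(n\log n)$
multiplications would require new circuit lower bounds, and leaves the range up
to this threshold open. One can also reduce the number of variables to $2s+1$ by
the method of Gabizon and Raz~\cite{GR08}. This leads to hitting sets of size
$n2^{O(s^2)}$, or $n2^{O(s\log s)}$ if the degree is polynomial in~$s$.

As for question (B), efficient tests are known under further restrictions.
They cover read-once formulas~\cite{SV15}, formulas that read each variable at
most three or four times~\cite{MRS14,KS26}, and bounded-read formulas that are
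multilinear~\cite{AMV15} or of bounded depth~\cite{ASSS16}. In characteristic
zero there are subexponential tests for circuits of constant
depth~\cite{LST21}. See~\cite{BLM26} for recent progress on sums of powers and
noncommutative branching programs. We know of no subexponential test for general
formulas reading each variable five times. The Boolean counterpart of (B) was
solved by Impagliazzo, Meka and Zuckerman~\cite{IMZ19}.

\subsection{Main Results}

We answer both questions affirmatively. Let $M(f)$ be the number of nonscalar
multiplications needed to compute~$f$ without divisions. Let $E(f)$ be the least
number of leaves labelled by variables in a formula for~$f$. Finally, let $D(f)$
be the least value of $\sum_{i\ge1}\rk A_i$ over all representations
$f=\det(A_0+\sum_iX_iA_i)$ by matrices of any size. An algebraic branching
program with $s$ edges labelled by variables, and all others by constants, gives
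$D(f)\le s$. The approximative versions $\bM\le M$, $\bE\le E$, $\bD\le D$ of these
measures are defined in Section~\ref{se:approx}.

\begin{theorem}\label{th:circuit}
Let $n,s\ge1$ and consider all $f\in k[X_1,\dots,X_n]$ with $\bM(f)\le s$.
\begin{enumerate}
\item[\rm(1)] This class has an explicit hitting set of size $n2^{O(s)}$.
\item[\rm(2)] For every integer $\Delta\ge(2s+1)^2$ it has a generator of seed
length $O(1+s/\log\Delta)$ and degree $n+O(s\Delta)$. A circuit for the generator
can be built in time polynomial in $n$ and~$\Delta$.
\end{enumerate}
\end{theorem}

If $s\le Cn\log n$ and $\delta>0$, we may choose for $\Delta$ a fixed power of~$n$
so that the seed length is at most $\delta n$ for large~$n$. If $s=o(n\log n)$,
then $\Delta=n^3$ gives seed length~$o(n)$. This settles question~(A).
Part~(1) gives hitting sets of polynomial size for circuits with $O(\log n)$
multiplications.

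\begin{theorem}\label{th:formula}
Let $n\le s$.
\begin{enumerate}
\item[\rm(1)] The $f\in k[X_1,\dots,X_n]$ with $\bE(f)\le s$ have an explicit
hitting set of size $s^{O(\sqrt s)}$.
\item[\rm(2)] Those with $\bD(f)\le s$ have an explicit hitting set of size
$s^{O(s^{2/3})}$.
\end{enumerate}
\end{theorem}

This settles question (B). Neither theorem gives a polynomial-time test for
general circuits or formulas. We explain in Section~\ref{se:appl} why
substantially better bounds for these two models would entail new lower bounds.

The Newton polytope of $f$ is the convex hull of the set $\supp f$ of its
exponent vectors. Theorem~\ref{th:circuit} is a consequence of the following
structural result.

\begin{theorem}\label{th:vertex}
If $f\in k[X_1,\dots,X_n]$ is nonzero and $\bM(f)\le s$, then the Newton polytope
of $f$ has at most $9^{2n+s+1}$ vertices.
\end{theorem}

For $n=O(s)$ such a polynomial can have $2^{\Omega(ns)}$ monomials. The example
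$\prod_{i\le n}(1+X_i)$ shows that the number of vertices can be $2^{\Omega(s)}$.

The proof has a parallel in B\"urgisser's work on
factors~\cite{Bur04}. There the obstacle is a factor of exponential
multiplicity. It is overcome by replacing $f$ with a perturbed polynomial over a
local ring, computing with power series over the field of fractions, and checking
that the outcome survives the passage to the limit. Our obstacle is similar.
A vertex of the Newton polytope is a trailing term of possibly exponential order,
and in characteristic~$p$ derivatives may not see it at all. We perturb $f$ to a
polynomial $\Phi$ over a valuation ring of characteristic zero and expand $1/\Phi$
at each vertex. The expansions define linear forms on the cohomology of the
complement of $\{\Phi=0\}$, a space on which multiplicities have no effect. Their
independence is checked in the limit. For Theorem~\ref{th:formula} we need
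from~\cite{Bur04} only the idea of semicontinuity. The main step there is an
algebraic form of the recycling of randomness in~\cite{IMZ19}.

Section~\ref{se:approx} sets up the approximative measures and the perturbation.
Theorems~\ref{th:vertex} and~\ref{th:circuit} are proved in
Section~\ref{se:circuit}, and Theorem~\ref{th:formula} in
Section~\ref{se:formula}. Section~\ref{se:appl} contains consequences and open
problems.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Approximative Complexity}\label{se:approx}

Write $X=(X_1,\dots,X_n)$. To say that $M(F)\le s$ over some field means that
\begin{equation}\label{eq:slp}
 y_j=a_j\cdot b_j\quad(1\le j\le s),\qquad F=c,
\end{equation}
where $a_j,b_j$ are affine linear in $X,y_1,\dots,y_{j-1}$ and $c$ is affine linear
in $X,y_1,\dots,y_s$. Then $\deg F\le2^s$. Moreover, $F$ is a polynomial in $2s+1$
linear forms, namely the $X$-parts of the $a_j$, the $b_j$ and~$c$.

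Put $K=k(\epsilon)$ and $R=k[\epsilon]_{(\epsilon)}$. The following definition is
modelled on~\cite[Def.~2.1]{Bur04}.

\begin{definition}
For $f\in k[X]$, let $\bM(f)$ be the minimum of $M(F)$ over all $F\in R[X]$ with
$F_{\epsilon=0}=f$, where computations may use constants from~$K$. The measures
$\bE$ and $\bD$ are obtained from $E$ and $D$ in the same way.
\end{definition}

For $B\subseteq\{1,\dots,n\}$ let $X_B=(X_i)_{i\in B}$ and write
$f=\sum_\alpha f_\alpha X_B^\alpha$, where the $f_\alpha$ are polynomials in the other
variables. We denote by $\td_B(f)$ the transcendence degree of the family
$(f_\alpha)$ over the field of constants. This is the measure used by
Kalorkoti~\cite{Kal85}.

\begin{lemma}[Semicontinuity]\label{le:semi}
Let $F\in R[X]$ and $f=F_{\epsilon=0}$.
\begin{enumerate}
\item[\rm(1)] If $F$ is a polynomial in $r$ linear forms over $K$, then $f$ is a
polynomial in at most $r$ linear forms over~$k$.
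\item[\rm(2)] We have $\deg f\le\deg F$, and $\td_B(f)\le\td_B(F)$ for all~$B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N\subseteq K^n$ be the common kernel of the forms. As $R$ is a discrete
valuation ring, $N\cap R^n$ is a direct summand of $R^n$. Its image
$N_0\subseteq k^n$ therefore has codimension at most~$r$. The identity
$F(X+T\nu)=F(X)$ for $\nu\in N\cap R^n$, with $T$ an indeterminate, reduces to the
same identity for $f$ and~$N_0$. So $f$ is a polynomial in the linear forms
vanishing on~$N_0$.

(2) The bound on the degree is clear. A nonzero algebraic relation over $K$ among
some $F_\alpha$ can be scaled so that its coefficients lie in $R$ and are not all
divisible by~$\epsilon$. It then reduces to a nonzero relation among the
corresponding~$f_\alpha$.
\end{proof}

Next we enlarge the notion of approximation, allowing the prime $p$ to be a small
parameter along with~$\epsilon$.

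\begin{lemma}[Perturbation]\label{le:perturb}
Let $f\in k[X]$ with $\bM(f)\le s$. There are a subfield $L\subseteq\CC$, a discrete
valuation ring $(\cO,\fm)$ with field of fractions~$L$, and $\Phi\in\cO[X]$ such that
$M(\Phi)\le s$ over $L$ and
$$
 \supp(\Phi\bmod\fm)=\supp f .
$$
\end{lemma}

\begin{proof}
Take $F\in R[X]$ with $F_{\epsilon=0}=f$ and a computation~(\ref{eq:slp}) of $F$
over~$K$. Replace the coefficients of the $a_j,b_j,c$ by distinct
indeterminates~$z$. The new computation produces a polynomial $\Phi\in\ZZ[z][X]$.
Substituting the old coefficients defines a morphism $\ZZ[z,\epsilon]\to K$ that
sends $\Phi$ to~$F$.

Let $\Lambda\subseteq\ZZ[z,\epsilon]$ be the subring generated by $\epsilon$ and the
coefficients of~$\Phi$. It is mapped into $R$, so we get a morphism $\Lambda\to k$
sending $\Phi$ to~$f$. Its kernel $\fp$ is a prime ideal containing~$\epsilon$.
Thus $\Lambda_\fp$ is a Noetherian local domain that is not a field.

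Such a ring is dominated by a discrete valuation ring of any given finitely
generated extension of its field of fractions~\cite[Tag 00PH]{Stacks}. We apply
this to $L=\QQ(z,\epsilon)$, which embeds into~$\CC$, and obtain
$\cO\supseteq\Lambda$ with $\fm\cap\Lambda=\fp$. A coefficient of $\Phi$ lies in $\fm$
exactly when the corresponding coefficient of $f$ is zero.
\end{proof}

The constants of the computation of $\Phi$ need not lie in $\cO$. Only its
result does.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hitting Sets for Circuits}\label{se:circuit}

The proof has two steps. In Section~\ref{sse:vertex} we attach to each vertex of
the Newton polytope a cohomology class of a variety defined by few quadratic
equations, and we show that these classes are independent. In
Section~\ref{sse:isolate} we reduce the number of variables to $2s+1$ and apply
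the substitution that Klivans and Spielman~\cite{KS01} designed for sparse
polynomials. It suffices that this substitution keeps the vertices apart. The
other monomials may collide.

\subsection{Preliminaries}

We use two classical theorems.
\begin{itemize}
\item (Grothendieck~\cite{Gro66}.) For a smooth affine complex variety $U$, the
complex of regular algebraic differential forms computes $H^*(U,\CC)$.
\item (Milnor~\cite[Thm.~2]{Mil64}.) If a subset of $\RR^m$ is defined by
polynomial equations of degree at most $d$, then the sum of its Betti numbers is
at most $d(2d-1)^{m-1}$.
\end{itemize}

The next lemma is the folded Wronskian criterion,
see~\cite{GR08,FS12,GK16}. We write $k[Z]_{<m}$ for the space of univariate
polynomials of degree less than~$m$.

\begin{lemma}\label{le:wronski}
Let $\gamma\in k^\times$ have order at least $m$, and let $T\subseteq k[Z]_{<m}$ be a
subspace of dimension at least $b\ge1$. For all but at most $b(m-1)$ elements
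$\tau\in k$, the map
$$
 T\to k^b,\qquad P\mapsto\big(P(\tau),P(\gamma\tau),\dots,P(\gamma^{b-1}\tau)\big)
$$
is surjective.
\end{lemma}

\begin{proof}
Choose monic $P_1,\dots,P_b\in T$ of distinct degrees $d_1,\dots,d_b$. The polynomial
$\det[P_j(\gamma^{i-1}Z)]_{i,j\le b}$ has degree at most $\sum_jd_j\le b(m-1)$. Its
coefficient in degree $\sum_jd_j$ is the Vandermonde determinant of the distinct
elements $\gamma^{d_j}$. So it is nonzero, and any $\tau$ that is not a root will do.
\end{proof}

\subsection{Vertices of the Newton Polytope}\label{sse:vertex}

Let $L\subseteq\CC$ be a field and $0\ne\Phi\in L[X]$. We put
$$
 A=L[X_1^{\pm1},\dots,X_n^{\pm1},\Phi^{-1}],\qquad
 \theta_i=X_i\frac{\partial}{\partial X_i},\qquad
 H(\Phi)=A\Big/\sum_{i=1}^n\theta_i(A).
$$
Thus $H(\Phi)$ is a vector space over~$L$.

\begin{lemma}\label{le:betti}
If $M(\Phi)\le s$, then $\dim_LH(\Phi)\le9^{2n+s+1}$.
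\end{lemma}

\begin{proof}
The dimension does not change if we extend the scalars to $\CC$. Then $A$ is the
coordinate ring of $U=\{x\in(\CC^\times)^n\mid\Phi(x)\ne0\}$. Every regular $n$-form
on $U$ can be written uniquely as
$g\,\frac{dX_1}{X_1}\wedge\dots\wedge\frac{dX_n}{X_n}$ with $g\in A$. It is exact if and
only if $g\in\sum_i\theta_i(A)$. By Grothendieck's theorem,
$H(\Phi)\simeq H^n(U,\CC)$.

Take a computation~(\ref{eq:slp}) of $\Phi$. The variety $U$ is isomorphic to the
set of all $(x,x',y_0,\dots,y_s)\in\CC^{2n+s+1}$ with
$$
 x_ix_i'=1\quad(i\le n),\qquad y_j=a_jb_j\quad(1\le j\le s),\qquad y_0\,c=1 .
$$
Separating real and imaginary parts, we get equations of degree at most two in
$m=2(2n+s+1)$ real variables. Milnor's bound is $2\cdot3^{m-1}<9^{2n+s+1}$.
\end{proof}

Bounding Betti numbers in terms of a computation is a familiar device from lower
bounds for decision trees~\cite{Ben83,Yao97}. The Laurent expansions of $1/\Phi$ at
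the vertices of its own Newton polytope, and the corresponding cycles, are well
known over~$\CC$, see~\cite{FPT00,GK02}. What we need is a version for the
vertices of the limit polynomial.

\begin{proposition}\label{pro:indep}
Let $(\cO,\fm)$ be a discrete valuation ring with field of fractions
$L\subseteq\CC$, and let $\Phi\in\cO[X]$ be nonzero modulo~$\fm$. Let $V$ be the set of
vertices of the Newton polytope of $\Phi\bmod\fm$. Then the classes of $X^u/\Phi$,
$u\in V$, are linearly independent in $H(\Phi)$.
\end{proposition}

\begin{proof}
Let $\hat L$, $\hat\cO$, $\hat\fm$ be the completions, and normalize the absolute value
so that a generator of $\fm$ has value~$1/2$. Write $\Phi=\sum_uc_uX^u$ and let $S$ be
the support of $\Phi\bmod\fm$. Thus $|c_u|=1$ for $u\in S$ and $|c_u|\le1/2$ otherwise.

Fix $v\in V$. There is $w\in\ZZ^n$ with
\begin{equation}\label{eq:weight}
 \langle w,u-v\rangle\ge1\quad\text{for all }u\in S\setminus\{v\}.
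\end{equation}
Choose a real number $\rho\in(0,1)$ so close to $1$ that
$\rho^{\langle w,u-v\rangle}<2$ for all $u\in\supp\Phi$. Let $\mathcal A$ be the set of
formal series $g=\sum_{u\in\ZZ^n}g_uX^u$ over $\hat L$ such that
$|g_u|\rho^{\langle w,u\rangle}\to0$. With the norm
$\|g\|=\max_u|g_u|\rho^{\langle w,u\rangle}$, this is a commutative Banach algebra. The
$\theta_i$ act on it termwise as derivations. The constant term $\CT(g)=g_0$ is a
continuous linear form that vanishes on each $\theta_i(\mathcal A)$.

We have
$$
 \Phi=c_vX^v(1-h),\qquad h=-\sum_{u\ne v}\frac{c_u}{c_v}X^{u-v}.
$$
The terms of $h$ with $u\in S$ have norm at most $\rho$ by~(\ref{eq:weight}). The
others have norm less than $1$ by the choice of~$\rho$. Hence $\|h\|<1$ and $\Phi$ is a
unit of~$\mathcal A$. We obtain a morphism $A\to\mathcal A$, which commutes with the
$\theta_i$ by the quotient rule. Composing it with $\CT$ gives an $L$-linear map
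$\lambda_v\colon H(\Phi)\to\hat L$, and
\begin{equation}\label{eq:ct}
 \lambda_v(X^u/\Phi)=c_v^{-1}\sum_{j\ge0}\CT\big(X^{u-v}h^j\big)\qquad(u\in V).
\end{equation}

We now pass to the limit. The coefficients of $h$ lie in $\cO$, so the convergent
series~(\ref{eq:ct}) has its value in $\hat\cO$ and may be reduced termwise
modulo~$\hat\fm$. Give $X^u$ the weight $\langle w,u\rangle$. By~(\ref{eq:weight}), all
monomials of $h\bmod\fm$ have positive weight, and so has $X^{u-v}$ for
$u\in V\setminus\{v\}$. A Laurent polynomial all of whose monomials have positive
weight has no constant term. Therefore only the term with $u=v$ and $j=0$
survives:
$$
 \lambda_v(X^u/\Phi)\equiv
 \begin{cases}c_v^{-1}&\text{if }u=v,\\ 0&\text{if }u\ne v\end{cases}
 \pmod{\hat\fm}.
$$
So the matrix $[\lambda_v(X^u/\Phi)]_{u,v\in V}$ is invertible over $\hat\cO$, and the
classes are independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vertex}]
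Take $\Phi$ from Lemma~\ref{le:perturb}. The polynomials $f$ and $\Phi\bmod\fm$ have the
same Newton polytope. By Proposition~\ref{pro:indep} it has at most
$\dim H(\Phi)$ vertices, and Lemma~\ref{le:betti} bounds this dimension.
\end{proof}

\subsection{Isolation of a Vertex}\label{sse:isolate}

For a prime $q$ and $a\in\{0,\dots,q-1\}$, let $w_j(a)\in\{0,\dots,q-1\}$ be the
residue of $a^{j-1}$ modulo~$q$, with $w_1(a)=1$.

\begin{lemma}\label{le:isolate}
Let $g\in k[Y_1,\dots,Y_r]$ be a nonzero polynomial whose Newton polytope has at
most $N$ vertices. Suppose that $N^2((r-1)/q)^m<1$. Then there are $a_1,\dots,a_m$ such
that $g$ remains nonzero under the substitution
$Y_j\mapsto\prod_{l=1}^mT_l^{w_j(a_l)}$.
\end{lemma}

\begin{proof}
On exponents, the substitution acts by the linear map $W\colon\RR^r\to\RR^m$ with
matrix $[w_j(a_l)]$. Choose the $a_l$ independently and uniformly. Let $u$ be the
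difference of two distinct vertices, divided by the greatest common divisor of
its entries. Then $\sum_ju_jZ^{j-1}$ is nonzero modulo $q$ and has at most $r-1$
roots there. Hence $Wu=0$ with probability at most $((r-1)/q)^m$. It follows that
for some choice, $W$ is injective on the vertices of the Newton polytope $\Pi$
of~$g$.

The preimage in $\Pi$ of a vertex of $W(\Pi)$ is a face of $\Pi$ whose vertices all
have the same image. It is thus a single vertex. The corresponding term of $g$
cannot cancel with any other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:circuit}]
Put $r=2s+1$ and $N=9^{5s+3}$, and fix $\gamma\in k^\times$ of order at least~$n$. Let
$f\ne0$ with $\bM(f)\le s$. We may assume that $f$ is not constant. By
Lemma~\ref{le:semi}(1), $f$ is a polynomial in $r'$ independent linear forms, where
$1\le r'\le r$. Consider the substitution
\begin{equation}\label{eq:condense}
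 X_i\mapsto\sum_{j=1}^r(\gamma^{j-1}\tau)^{i-1}Y_j\qquad(1\le i\le n).
\end{equation}
It sends $\sum_ic_iX_i$ to $\sum_jP(\gamma^{j-1}\tau)Y_j$, where $P=\sum_ic_iZ^{i-1}$. By
Lemma~\ref{le:wronski}, the $r'$ forms remain independent for all but fewer than
$rn$ values of~$\tau$. For such $\tau$, the polynomial $f$ is sent to a nonzero
$g\in k[Y_1,\dots,Y_r]$. As the substitution is linear, $\bM(g)\le s$. So
$\deg g\le2^s$, and by Theorem~\ref{th:vertex} the Newton polytope of $g$ has at most
$9^{2r+s+1}=N$ vertices.

(1) Choose a prime $q$ with $rN^2\le q\le2rN^2$. By Lemma~\ref{le:isolate} with $m=1$,
there is $a$ such that $g(T^{w_1(a)},\dots,T^{w_r(a)})$ is nonzero. Its degree is less
than $2^sq$. Let $\tau$ run through $rn$ elements of $k$, let $a$ run through
$\{0,\dots,q-1\}$, and let $t$ run through $2^sq$ elements of~$k$. The points obtained
from~(\ref{eq:condense}) with $Y_j=t^{w_j(a)}$ form a hitting set of size at most
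$rn2^sq^2=n2^{O(s)}$.

(2) Choose a prime $q$ with $\Delta\le q\le2\Delta$, and put
$m=\lceil4\log N/\log\Delta\rceil$. Since $r^2\le q$, we have $(r-1)/q<q^{-1/2}$, so
Lemma~\ref{le:isolate} applies. Let $\ell_0,\dots,\ell_{q-1}$ be the Lagrange basis for
$q$ distinct elements $\beta_0,\dots,\beta_{q-1}$ of~$k$. The generator is the
composition of~(\ref{eq:condense}) with
$$
 Y_j\mapsto\prod_{l=1}^m\ \sum_{a=0}^{q-1}\ell_a(Z_l)\,T_l^{w_j(a)},
$$
where $\tau$, the $T_l$ and the $Z_l$ are the $2m+1$ seed variables. Fixing a good
$\tau$ and putting $Z_l=\beta_{a_l}$ gives the substitution of Lemma~\ref{le:isolate}.
Hence $f$ does not vanish on the generator. The degree is at most
$n+2mq=n+O(s\Delta)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hitting Sets for Formulas}\label{se:formula}

We divide the variables into blocks, each of which is read only a few times. The
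restriction of the formula to one block then depends on few parameters. We feed
all blocks from one common vector space. When the parameters of a block are
fixed, the common vector is still free to move on a variety of large dimension,
and we project this variety onto the block.

This is the strategy of~\cite{IMZ19}, with dimension in place of entropy. The
analogy between the two is the theme of~\cite{GR08,DGW09}.

\subsection{Parameters of a Block}

Part (1) of the next lemma is the counting argument of Kalorkoti~\cite{Kal85}.
Both parts hold over any field.

\begin{lemma}\label{le:param}
Let $F\ne0$ and $B\subseteq\{1,\dots,n\}$.
\begin{enumerate}
\item[\rm(1)] If $F$ has a formula in which the variables of $B$ label $w$ leaves,
then $\td_B(F)\le\max\{1,4w\}$.
\item[\rm(2)] If $F=\det(A_0+\sum_iX_iA_i)$ and $\sum_{i\in B}\rk A_i=w$, then
$\td_B(F)\le w^2+1$. Moreover, $\deg F\le\sum_{i\ge1}\rk A_i$.
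\end{enumerate}
\end{lemma}

\begin{proof}
(1) The case $w=0$ is clear. Otherwise, the paths from the $w$ leaves to the root
form a tree with $w-1$ branching gates. These gates cut it into $2w-1$ segments.
Along a segment, the value $y$ is repeatedly added to or multiplied by polynomials
not involving $X_B$. So the segment computes $Py+Q$ for two such polynomials $P,Q$.
The coefficients of $F$ with respect to $X_B$ are polynomials in these $4w-2$
quantities.

(2) We may extend the constants to an algebraically closed field. Choose $\xi$ such
that $F$ remains nonzero for $X_B=\xi$, and let $A'$ be the resulting matrix. It is
invertible over the field of rational functions in the other variables. Write
$\sum_{i\in B}(X_i-\xi_i)A_i=U\Gamma V$ with constant matrices $U,V$ and a diagonal
$w\times w$ matrix $\Gamma$ whose diagonal entries are among the $X_i-\xi_i$. Then
$$
 F=\det A'\cdot\det\big(I_w+\Gamma\,VA'^{-1}U\big).
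$$
The coefficients of $F$ lie in the field generated by $\det A'$ and the $w^2$ entries
of $VA'^{-1}U$. The degree bound follows by taking $B=\{1,\dots,n\}$.
\end{proof}

\subsection{Reuse of the Seed}

Let $\beta,\omega\ge1$ be integers and $m=\beta+\omega$. Fix $\gamma\in k^\times$ of order
at least $m$ and a set $\Theta\subseteq k$ of $\beta m$ elements. For a block $B$ of at
most $\beta$ variables and $\tau\in\Theta$, let
$$
 e_{B,\tau}\colon k[Z]_{<m}\to k^B,\qquad
 P\mapsto\big(P(\tau),P(\gamma\tau),\dots,P(\gamma^{|B|-1}\tau)\big).
$$

\begin{proposition}\label{pro:reuse}
Let $0\ne f\in k[X]$. Let $B_1,\dots,B_t$ be disjoint nonempty blocks with
$|B_j|\le\beta$ and $\td_{B_j}(f)\le\omega$. Then there are $\tau_1,\dots,\tau_t\in\Theta$
such that the substitution
$$
 X_{B_j}=e_{B_j,\tau_j}(P)\qquad(1\le j\le t)
$$
turns $f$ into a nonzero polynomial in the $m$ coefficients of $P$ and the variables
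outside the blocks.
\end{proposition}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $f_j$ be the polynomial obtained
by substituting for the first $j$ blocks, so $f_0=f$. Suppose that
$\tau_1,\dots,\tau_{j-1}$ have been chosen with $f_{j-1}\ne0$, and put $B=B_j$. Choose
$P_0\in k[Z]_{<m}$ and values $\xi$ for the variables outside $B_1\cup\dots\cup B_j$
such that
$$
 g:=f_{j-1}(P_0,X_B,\xi)\in k[X_B]
$$
is nonzero. Consider the morphism
$$
 \pi\colon k[Z]_{<m}\to k[X_B]_{\le\deg f},\qquad P\mapsto f_{j-1}(P,X_B,\xi).
$$
It factors through the map whose components are the coefficients of $f$ with
respect to $X_B$. So the closure of its image has dimension at most
$\td_B(f)\le\omega$. By the theorem on the dimension of fibres, every irreducible
component of the nonempty fibre $\pi^{-1}(g)$ has dimension at least
$m-\omega=\beta$.

Let $C$ be such a component. The fibre may have a large multiplicity along $C$, but
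we need $C$ only as a reduced variety. As such it has a smooth point, in any
characteristic. The tangent space at this point is a subspace of $k[Z]_{<m}$ of
dimension at least~$\beta$. By Lemma~\ref{le:wronski}, there is $\tau_j\in\Theta$ such
that $e_{B,\tau_j}$ maps it onto~$k^B$. A morphism to $k^B$ whose differential is
surjective at a smooth point is dominant. Hence there is $P\in C$ with
$g(e_{B,\tau_j}(P))\ne0$. Since $\pi(P)=g$, we conclude that
$$
 f_j(P,\xi)=\pi(P)\big(e_{B,\tau_j}(P)\big)\ne0 .
$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:formula}]
In case (1) put $b=\lceil s^{1/2}\rceil$ and $\omega=8b$. In case (2) put
$b=\lceil s^{1/3}\rceil$ and $\omega=4b^2+1$. In both cases let $\beta=2b$,
$m=\beta+\omega$ and $t=\lfloor6s/b\rfloor+1$.

A {\em pattern} is a partition of $\{1,\dots,n\}$ into at most $t$ intervals, each of
which is either a singleton marked as free, or has length at most $\beta$ and
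carries a label from~$\Theta$. There are at most $(n(\beta m+1)+1)^t=s^{O(t)}$
patterns. A pattern defines a linear map from a space of dimension at most $m+t$ to
$k^n$: the free variables are arbitrary, and an interval $B$ with label $\tau$
receives $e_{B,\tau}(P)$, for one common $P\in k[Z]_{<m}$. Our hitting set is the
union, over all patterns, of the image of a grid with $s+1$ points in each
direction. Its size is $s^{O(m+t)}$, which is $s^{O(\sqrt s)}$ in case (1) and
$s^{O(s^{2/3})}$ in case~(2).

Let $f\ne0$ be in the class, and write $f=F_{\epsilon=0}$, where $F$ has a formula or a
determinantal representation of cost at most $s$ over~$K$. Let $s_i$ be the number
of leaves labelled $X_i$, or the rank of $A_i$, respectively. Give the index $i$ the
weight $1+s_i$. The total weight is at most~$2s$.

We mark as free the indices of weight greater than~$b$. There are at most $2s/b$ of
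them, so the other indices form at most $2s/b+1$ runs. We scan each run from left
to right and close an interval as soon as its weight reaches~$b$. All resulting
intervals have weight at most $2b$. At most $2s/b$ of them have weight at least
$b$, and each run contributes at most one more. Together with the free singletons
we get at most $t$ intervals.

Each interval $B$ that is not free has $|B|\le\beta$. By Lemma~\ref{le:param} and
Lemma~\ref{le:semi}(2), it satisfies $\td_B(f)\le\td_B(F)\le\omega$.
Proposition~\ref{pro:reuse} now provides labels such that $f$ is nonzero on the
image of the linear map of this pattern. As $\deg f\le\deg F\le s$, it is nonzero at
some point of the grid.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to Identity Testing}\label{se:appl}

Evaluating at the points of the hitting sets gives deterministic algorithms.

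\begin{corollary}\label{cor:algo}
Over $\ZZ$ or a fixed finite field, one can decide deterministically whether
\begin{enumerate}
\item[\rm(1)] a division-free circuit with $s$ nonscalar multiplications computes
zero, in time $2^{O(s)}$ times a polynomial in the input length;
\item[\rm(2)] a formula in which $s$ leaves are labelled by variables computes zero,
in time $s^{O(\sqrt s)}$ times a polynomial in the input length.
\end{enumerate}
In particular, formulas in $n$ variables that read each variable at most $\kappa$
times can be tested in time $2^{O(\sqrt{\kappa n}\log(\kappa n))}$ times a polynomial
in the input length.
\end{corollary}

\begin{proof}
Over $\ZZ$ take $\gamma=2$ and use the first positive integers wherever distinct
elements are required. In (1) the coordinates then have $2^{O(s)}n^{O(1)}$ bits. Each
nonscalar multiplication at most doubles the largest bit length so far, and each
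other operation increases it by at most the input length. In (2) we discard the
variables that do not occur, so $n\le s$, and all numbers have polynomial length.
Over a finite field, an extension with $n2^{O(s)}$ or $s^{O(1)}$ elements,
respectively, and a generator $\gamma$ of its multiplicative group are found by
exhaustive search.
\end{proof}

Theorem~\ref{th:vertex} also says something about factors. In contrast to the main
theorem of~\cite{Bur04}, it bounds only a combinatorial invariant of the factor,
but it needs no assumption on the degree or the characteristic.

\begin{corollary}
If the Newton polytope of $g\in k[X_1,\dots,X_n]$ has $N$ vertices, then every
nonzero multiple $f$ of $g$ satisfies $\bM(f)\ge\log_9N-2n-1$.
\end{corollary}

\begin{proof}
The Newton polytope of $g$ is a Minkowski summand of that of $f$, so the latter has
at least $N$ vertices.
\end{proof}

\begin{remark}
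The argument of Heintz and Schnorr~\cite{HS80} indicates how much room is left.
Suppose that formulas with $s$ leaves had hitting sets over $\QQ$ constructible in
$2^{s^{1/2-\delta}}$ bit operations. By solving a linear system, we would find a
nonzero multilinear polynomial in $\ell=\lfloor s^{1/2-\delta}\rfloor+1$ variables that
vanishes on the set. Its coefficients would be computable in time $2^{O(\ell)}$, and
its formula size would exceed $\ell^{2+\delta}$ for large~$\ell$. Likewise, a hitting
set constructible in $2^{o(s)}$ bit operations in Theorem~\ref{th:circuit}(1) would
give univariate polynomials of degree at most $d$, computable in time $d^{O(1)}$,
whose multiplicative complexity is not $O(\log d)$. We know of no lower bound of
either kind.
\end{remark}

No such obstacle is visible when each variable is read a bounded number of times.
In this case Corollary~\ref{cor:algo} is subexponential, but it is far from the
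bounds known for four or fewer reads.

\begin{problem}
For fixed $\kappa$, do the formulas reading each variable at most $\kappa$ times have
explicit hitting sets of quasi-polynomial size?
\end{problem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}\small

\bibitem{ASSS16} M.~Agrawal, C.~Saha, R.~Saptharishi, and N.~Saxena.
Jacobian hits circuits: hitting sets, lower bounds for depth-$D$ occur-$k$ formulas
and depth-3 transcendence degree-$k$ circuits. {\em SIAM J. Comput.} 45, 2016.

\bibitem{AMV15} M.~Anderson, D.~van Melkebeek, and I.~Volkovich.
Deterministic polynomial identity tests for multilinear bounded-read formulae.
{\em Comput. Complexity} 24, 2015.

\bibitem{And22} R.~Andrews.
On matrix multiplication and polynomial identity testing.
In {\em Proc.\ 63rd FOCS}, 2022. arXiv:2208.01078.

\bibitem{BS83} W.~Baur and V.~Strassen.
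The complexity of partial derivatives. {\em Theoret. Comput. Sci.} 22, 1983.

\bibitem{Ben83} M.~Ben-Or.
Lower bounds for algebraic computation trees. In {\em Proc.\ 15th STOC}, 1983.

\bibitem{BLM26} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi, P.~Shastri,
and A.~K. Sinhababu.
Hitting sets from derivations: Waring rank and noncommutative ABPs.
arXiv:2609.34436, 2026.

\bibitem{Bur04} P.~B\"urgisser.
The complexity of factors of multivariate polynomials.
{\em Found. Comput. Math.} 4(4):369--396, 2004. Corrected version on arXiv, 2018.

\bibitem{CKSV22} P.~Chatterjee, M.~Kumar, A.~She, and B.~L. Volk.
Quadratic lower bounds for algebraic branching programs and formulas.
{\em Comput. Complexity} 31, 2022.

\bibitem{DGW09} Z.~Dvir, A.~Gabizon, and A.~Wigderson.
Extractors and rank extractors for polynomial sources.
{\em Comput. Complexity} 18, 2009.

\bibitem{FS12} M.~A. Forbes and A.~Shpilka.
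On identity testing of tensors, low-rank recovery and compressed sensing.
In {\em Proc.\ 44th STOC}, 2012.

\bibitem{FPT00} M.~Forsberg, M.~Passare, and A.~Tsikh.
Laurent determinants and arrangements of hyperplane amoebas.
{\em Adv. Math.} 151, 2000.

\bibitem{GR08} A.~Gabizon and R.~Raz.
Deterministic extractors for affine sources over large fields.
{\em Combinatorica} 28, 2008.

\bibitem{GK02} O.~A. Gelfond and A.~G. Khovanskii.
Toric geometry and Grothendieck residues. {\em Mosc. Math. J.} 2, 2002.

\bibitem{Gro66} A.~Grothendieck.
On the de Rham cohomology of algebraic varieties.
{\em Publ. Math. IH\'ES} 29, 1966.

\bibitem{GK16} V.~Guruswami and S.~Kopparty.
Explicit subspace designs. {\em Combinatorica} 36, 2016.

\bibitem{HS80} J.~Heintz and C.-P. Schnorr.
Testing polynomials which are easy to compute. In {\em Proc.\ 12th STOC}, 1980.

\bibitem{IMZ19} R.~Impagliazzo, R.~Meka, and D.~Zuckerman.
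Pseudorandomness from shrinkage. {\em J. ACM} 66, 2019.

\bibitem{KI04} V.~Kabanets and R.~Impagliazzo.
Derandomizing polynomial identity tests means proving circuit lower bounds.
{\em Comput. Complexity} 13, 2004.

\bibitem{Kal85} K.~Kalorkoti.
A lower bound for the formula size of rational functions.
{\em SIAM J. Comput.} 14, 1985.

\bibitem{KS26} N.~Kaplan and A.~Shpilka.
Polynomial identity testing for read-4 arithmetic formulas. Preprint, 2026.

\bibitem{KS01} A.~Klivans and D.~Spielman.
Randomness efficient identity testing of multivariate polynomials.
In {\em Proc.\ 33rd STOC}, 2001.

\bibitem{LST21} N.~Limaye, S.~Srinivasan, and S.~Tavenas.
Superpolynomial lower bounds against low-depth algebraic circuits.
In {\em Proc.\ 62nd FOCS}, 2021.

\bibitem{MRS14} M.~Mahajan, B.~V.~R. Rao, and K.~Sreenivasaiah.
Monomials, multilinearity and identity testing in simple read-restricted circuits.
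{\em Theoret. Comput. Sci.} 524, 2014.

\bibitem{Mil64} J.~Milnor.
On the Betti numbers of real varieties. {\em Proc. Amer. Math. Soc.} 15, 1964.

\bibitem{SV15} A.~Shpilka and I.~Volkovich.
Read-once polynomial identity testing. {\em Comput. Complexity} 24, 2015.

\bibitem{Stacks} The Stacks Project Authors. {\em The Stacks Project}.

\bibitem{Yao97} A.~C.-C. Yao.
Decision tree complexity and Betti numbers. {\em J. Comput. System Sci.} 55, 1997.

\end{thebibliography}

\end{document}
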